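\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{hyperref}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\F{\mathbf{F}}
\def\OL{\mathcal{O}}
\def\HH{\mathcal{H}}
\def\LL{\mathcal{L}}
\def\p{\mathfrak{p}}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Gal{\mathrm{Gal}}
\def\Pic{\mathrm{Pic}}
\def\Spec{\mathrm{Spec}}
\def\length{\mathrm{length}}
\def\ord{\mathrm{ord}}
\def\rhobar{\overline{\rho}}
\def\chibar{\overline{\chi}}
\def\zbar{\overline{z}}
\def\eps{\epsilon}
\DeclareMathOperator\Tr{Tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[A reciprocity law in weight one]{A reciprocity law between Maass forms and Galois representations in weight one}
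\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a reciprocity law which equates, modulo~$2$, the spectral asymmetry of Maass forms of weight one with a count, over varying~$p$, of odd mod~$p$ Galois representations unramified at~$p$. To do so, we show that ratios of signed products of spectral parameters have powers which are totally real algebraic numbers. These numbers are Galois equivariant, and their valuations at good primes are given by lengths of deformation rings.
\end{abstract}

\maketitle

\section{Introduction}

The theorems of~\cite{CG} and~\cite{Cal} identify the deformation ring of an odd representation $\rhobar: G_{\Q} \rightarrow \GL_2(\overline{\F}_p)$ unramified at~$p$ with a Hecke algebra of weight one; see also~\cite{IKM}. If~$\rhobar$ has large image, this ring is finite and the corresponding Katz form has no lift to characteristic zero. Such forms were found by Mestre, Buzzard and Schaeffer~\cite{Edi,Buz,Sch}, and at a given level their characteristics look random. Modularity lifting treats each characteristic separately. We show here that the different characteristics are bound together by a reciprocity law, and that its archimedean term is supplied by \emph{Maass forms} of weight one. Individually, these Maass forms are not expected to have algebraic Hecke eigenvalues or Galois representations.

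Let $N \ge 5$ be odd, let~$\chi$ be an odd Dirichlet character modulo~$N$, and let~$\nu$ be the sign character of $\SL_2(\F_2) \simeq S_3$. Let~$\HH(\chi)$ be the Hilbert space of functions on the upper half plane with
$$u(\gamma z) = \nu(\gamma) \chi(d) (cz+d) u(z) \quad \text{for } \gamma = \left(\begin{smallmatrix} a & b \\ c & d \end{smallmatrix}\right) \in \Gamma_0(N), \qquad \int |u|^2 \, \frac{dx\,dy}{y} < \infty.$$
Integrals are taken over a fundamental domain. The operator
$$(Du)(z) = 2y \, \frac{\partial u}{\partial \zbar}(-\zbar)$$
is self-adjoint on~$\HH(\chi)$ with discrete spectrum. We write~$\Spec(\chi)$ for the multiset of its eigenvalues. If $Du = tu$, then $y^{1/2}u$ is a Maass form of weight one with Laplace eigenvalue $1/4 + t^2$. Thus~$D$ attaches a sign to the usual spectral parameter, and $t = 0$ exactly for holomorphic forms. For primitive~$\chi$, the substitution $z \mapsto 2z$ identifies~$\HH(\chi)$ with the span of the weight one Maass newforms of level~$4N$ and character~$\chi$. Their spectral asymmetry is
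$$\eta(\chi) = \lim_{T \rightarrow \infty} \sum_{t \in \Spec(\chi)} \mathrm{sign}(t) \, e^{-t^2/T^2}.$$

On the Galois side, let~$\p$ be a prime of a cyclotomic field containing the values of~$\chi$. Suppose that~$\p$ is unramified over a prime $p \nmid 6N$, and put
$$r(\chi,\p) = \sum_{\rhobar} \length \, R_{\rhobar}.$$
Here~$\rhobar$ runs over the isomorphism classes of irreducible representations $G_{\Q} \rightarrow \GL_2(\overline{\F}_p)$ which are unramified at~$p$, of conductor~$4N$, and of determinant $\chi \bmod \p$. The $W(\overline{\F}_p)$-algebra~$R_{\rhobar}$ is the minimal deformation ring. It classifies deformations with determinant~$\chi$ in which every inertia group, including the one at~$p$, has the same image as in~$\rhobar$.

\begin{theorem} \label{theorem:law}
Let $q \equiv 7 \bmod 8$ be prime, and let~$\chi$ be a character modulo~$q$ of order~$2m$, where $m > 1$ is prime to~$6$. Put $K = \Q(\zeta_m)$, and assume that complex conjugation fixes no prime of~$K$ dividing~$6m$. Then~$\eta(\chi)$ exists, $\xi(\chi) = m\eta(\chi)/2$ is an integer, and
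$$\sum_{\sigma \in \Gal(K/\Q)/\{\pm 1\}} \xi(\chi^{\sigma}) \ \equiv \ \sum_{\p = \overline{\p}} r(\chi,\p) \pmod 2.$$
The right hand side is a finite sum over primes of~$K$. Every representation counted in it has projective image containing~$\mathrm{PSL}_2(\F_p)$.
\end{theorem}

The hypotheses hold, for instance, when $m = 55$ and $q \equiv 111 \bmod 440$. The theorem is the Hilbert reciprocity law for a totally real number built from the Maass spectrum, and the construction of that number is our main result.

Call~$\chi$ \emph{acyclic} if $0 \notin \Spec(\chi)$. Call two odd characters $\chi,\chi'$ modulo~$N$ \emph{linked} if~$\chi/\chi'$ has odd order and is trivial on the elliptic and parabolic elements of~$\Gamma_0(N)$. For squarefree~$N$, it is enough that~$\chi/\chi'$ have order prime to~$6$. For a function~$f$, write
$$\langle f \rangle_{\chi,\chi'} = \lim_{T \rightarrow \infty} \Bigl( \sum_{t \in \Spec(\chi)} f(t) e^{-t^2/T^2} - \sum_{t \in \Spec(\chi')} f(t) e^{-t^2/T^2} \Bigr).$$
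Take $\log t = \log |t| + \pi i$ for $t < 0$, and define
$$\tau(\chi,\chi') = \exp \langle \log \rangle_{\chi,\chi'}, \qquad n(\chi,\chi') = \langle \mathbf{1}_{t<0} \rangle_{\chi,\chi'}.$$
Thus~$\tau$ is the regularized product of the parameters for~$\chi$ divided by that for~$\chi'$, and $\tau = |\tau| e^{\pi i n}$.

The holomorphic forms in~$\HH(\chi)$ are the sections of a line bundle~$\LL_{\chi}$ on~$X_0(N)$, which is defined over $\Z[1/N,\chi]$ (see~\S\ref{section:bundles}). For a prime $\p \nmid N$ of a number field $K \supset \Q(\chi)$, let~$e(\chi,\p)$ be the length of the $\OL_{K,\p}$-module $H^1(X_0(N),\LL_{\chi}) \otimes \OL_{K,\p}$.

\begin{theorem} \label{theorem:main}
Let~$\chi$ and~$\chi'$ be linked and acyclic. Let~$m$ be the order of~$\chi/\chi'$, and let $K = \Q(\chi,\chi')$. Then the limits defining~$\tau$ and~$n$ exist, and $\alpha(\chi,\chi') = \tau(\chi,\chi')^{m^2}$ has the following properties.
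\begin{enumerate}
\item It lies in the maximal totally real subfield~$K^+$ of~$K$, and $\alpha(\chi,\chi')^{\sigma} = \alpha(\chi^{\sigma},\chi'^{\sigma})$ for all $\sigma \in \Gal(K/\Q)$.
\item The number $m \cdot n(\chi,\chi')$ is an integer, and the sign of~$\alpha(\chi,\chi')$ is $(-1)^{m \cdot n(\chi,\chi')}$.
\item For every prime $\p \nmid N$ of~$K$,
$$\ord_{\p} \, \alpha(\chi,\chi') = m^2 \bigl( e(\chi,\p) - e(\chi',\p) \bigr).$$
If~$\chi$ and~$\chi'$ are primitive and $\p \nmid 6N$ is unramified, then~$e$ may be replaced by~$r$.
\item If $\p \nmid N$, $\chi \equiv \chi' \bmod \p$ and $e(\chi',\p) = 0$, then $\alpha(\chi,\chi') \equiv 1 \bmod \p$.
\end{enumerate}
\end{theorem}

\subsection{Theorem~\ref{theorem:main} implies Theorem~\ref{theorem:law}} \label{section:deduction}
Let~$\eps$ be the quadratic character modulo~$q$. We first check that~$\eps\psi$ is acyclic whenever $\psi \ne 1$ has order prime to~$6$. Otherwise, by~\cite{DS} and Lemma~\ref{lemma:two}, there is an irreducible Artin representation, unramified outside~$2q$, whose projective inertia groups are cyclic of order~$3$ at~$2$ and of order at least~$10$ at~$q$. Its projective image must be dihedral. Both inertia groups then lie in the cyclic subgroup of index two, which gives an everywhere unramified quadratic field. This is impossible. Together with Dickson's classification, the same argument proves the assertion about projective images.

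The dimension~$h_0$ of the kernel of~$D$ on~$\HH(\eps)$ is even. Indeed, complex conjugation permutes the newforms in this kernel, and a fixed newform would be induced from~$\Q(\sqrt{-q})$. Since~$2$ splits in that field, Lemma~\ref{lemma:two} excludes this. By Lemma~\ref{lemma:dirac}, $\Spec(\eps)$ is symmetric about~$0$. Proposition~\ref{prop:limits} now gives
\begin{equation} \label{eq:eta}
\eta(\eps\psi) = h_0 - 2 n(\eps\psi,\eps).
\end{equation}
Hence $\xi(\eps\psi) = m\eta(\eps\psi)/2$ is an integer for every $\psi \ne 1$ of order dividing~$m$. It changes sign when~$\psi$ is inverted.

The hypothesis on~$m$ forces it to have at least two prime factors. So~$K/K^+$ is ramified at every real place and at no finite place, and its inert primes are the~$\p$ with $\p = \overline{\p}$. None of them divides~$6mq$. Choose a prime $\ell \mid m$ and a character~$\chi'$ modulo~$q$ of order~$2\ell$. We have $m \cdot n(\chi,\chi') = \xi(\chi') - \xi(\chi)$, and similarly for the conjugates. The product formula for the norm residue symbols of~$\alpha(\chi,\chi')$ in~$K/K^+$ therefore reads
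$$\sum_{\sigma \in \Gal(K/\Q)/\{\pm 1\}} \bigl( \xi(\chi^{\sigma}) + \xi(\chi'^{\sigma}) \bigr) \equiv \sum_{\p = \overline{\p}} \bigl( r(\chi,\p) + r(\chi',\p) \bigr) \pmod 2.$$
The group $\Gal(K/\Q(\zeta_{\ell}))$ has even order. An involution in it fixes~$\chi'$ and differs from complex conjugation, so it pairs off the terms~$\xi(\chi'^{\sigma})$. It also pairs off the terms~$r(\chi',\p)$, because the cyclic decomposition group of~$\p$ contains only one involution. This proves Theorem~\ref{theorem:law}.

\medskip

When~$m$ is prime, the law becomes a congruence for the order of the torsion. Let~$h(\chi)$ be the order of the $\Z[1/N,\chi]$-module $H^1(X_0(N),\LL_{\chi})$.

\begin{theorem} \label{theorem:congruence}
Let $q \equiv 7 \bmod 8$ be prime, with quadratic character~$\eps$. Let~$\chi$ be a character modulo~$q$ of order~$2\ell$, where $\ell \ge 5$ is prime. Suppose that~$\LL_{\eps}$ has no non-zero section modulo~$\ell$. Then~$h(\chi)$ is a perfect square, and, with $\xi = \ell\eta/2$,
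$$\sqrt{h(\chi)} \ \equiv \ \left( \frac{h(\eps)}{\ell} \right) \prod_{\sigma \in \Gal(\Q(\zeta_{\ell})/\Q)/\{\pm 1\}} (-1)^{\xi(\chi^{\sigma})} \pmod{\ell}.$$
\end{theorem}

There is an abelian model for these statements. On a circle, replace~$\Spec(\chi)$ by $\Z + 1/2 - a/\ell$ and~$\Spec(\eps)$ by $\Z + 1/2$. Then~$\tau$ becomes $(1+\zeta_{\ell}^a)/2$, and the proof of Theorem~\ref{theorem:congruence} becomes a proof that $\left(\frac{2}{\ell}\right) = (-1)^{(\ell^2-1)/8}$.

Determinants of Laplacians have long been used to measure the size of torsion, as in~\cite{BV}, and arithmetic Riemann--Roch evaluates certain such determinants on modular curves~\cite{FP}. For compact Riemann surfaces, the identification of the absolute value of a twisted determinant with that of a theta function goes back to~\cite{RS,Qui,AMV,Fay}. These formulas concern positive real numbers. A reciprocity law needs signs, and it needs them for each Galois conjugate separately. We obtain them by letting the multiplier vary in a real torus of non-congruence characters. Finite propagation speed and periodicity on this torus force the signed product to be a theta function, with no need to compute a local index density or a contribution from the cusps. The congruence characters are torsion points of the torus, and this accounts for algebraicity. We know of no earlier result relating the signs of Maass parameters to mod~$p$ Galois representations.

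\begin{remark}
We do not answer the question in~\cite[Remark~4.4]{Cal} of whether representations with large image and no ramification at~$p$ exist for every~$p$. Our results constrain all characteristics together and do not single one out. We also leave the valuations of~$\alpha$ at primes dividing~$N$ undetermined, and we have not computed an instance in which the two sides of Theorem~\ref{theorem:law} are odd. The character~$\nu$ is there to remove the continuous spectrum and the reducible Galois representations.
\end{remark}

\subsection{Acknowledgements}
The passage from cohomology to deformation rings rests on the theorem of Calegari and Geraghty. Composing a lowering operator with a reflection is standard in the theory of Maass forms; see~\cite[\S4]{DFI}. The relation of spectral asymmetry to spectral flow and to the phase of a determinant comes from~\cite{APS,Wit}, and the topology of real theta bundles is studied in~\cite{OT}. The rational function of~\S\ref{section:function} is the one used to define the Weil pairing~\cite[\S20]{Mum}. Ideal classes attached to the coherent cohomology of modular curves were studied in weight two in~\cite{CPT}.

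\section{Preliminaries}

Write $\iota(z) = -\zbar$. Conjugation by~$\iota$ changes the signs of the off-diagonal entries of a matrix, so it preserves~$\Gamma_0(N)$, $\nu$ and~$\chi$. Let~$X$ be the compact Riemann surface~$X_0(N)(\C)$, and let~$g$ be its genus.

\subsection{The Dirac operator}

\begin{lemma} \label{lemma:dirac}
The operator~$D$ is essentially self-adjoint on smooth elements of~$\HH(\chi)$ with compact support modulo~$\Gamma_0(N)$. Moreover:
\begin{enumerate}
\item If~$u$ is supported in a closed $\iota$-stable set~$Z$, then~$e^{isD}u$ is supported within distance~$|s|$ of~$Z$.
\item The spectrum is discrete, with~$O(T^2)$ eigenvalues in $[-T,T]$ for $T \ge 1$. In particular, the resolvent lies in the Schatten class~$\mathcal{S}_3$.
\item $\Spec(\chibar) = -\Spec(\chi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $y \, \partial_{\zbar} u$ has automorphy factor $\nu(\gamma)\chi(d)(c\zbar + d)$, and composing with~$\iota$ restores the original factor. The map $u \mapsto (u, u \circ \iota)$ intertwines~$D$ with the usual Dirac operator
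$$(u,w) \mapsto (-2y \, \partial_z w, \ 2y \, \partial_{\zbar} u).$$
Hence~$D$ is the restriction of the Dirac operator of the complete surface of level~$\Gamma(4N)$ to the invariants of a finite group of unitary operators. Essential self-adjointness and~(1) follow from~\cite{Che}.

One computes that
$$y^{1/2} D^2 y^{-1/2} = -y^2(\partial_x^2 + \partial_y^2) + iy \, \partial_x - \tfrac14,$$
which is the weight one Laplacian minus~$1/4$. Let~$\gamma$ be a unipotent generator of the stabilizer of a cusp, modulo~$\pm 1$. The width of the cusp is odd, so $\nu(\gamma) = -1$. Also $\gamma^N \equiv 1 \bmod N$, so~$\chi(\gamma)$ has odd order. The multiplier is therefore non-trivial at every cusp. In this case there is no continuous spectrum and Weyl's law holds~\cite{Hej}, which gives~(2).

Finally, $u \mapsto \overline{u \circ \iota}$ is an antilinear isometry $\HH(\chi) \rightarrow \HH(\chibar)$ which anticommutes with~$D$.
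\end{proof}

\subsection{Line bundles on modular curves} \label{section:bundles}
The discriminant form~$\Delta$ vanishes to odd order~$w_c$ at each cusp~$c$ of~$X_1(N)$. Let $C = \sum \frac12 (w_c+1) c$, and let $\pi: X_1(N) \rightarrow X_0(N)$ be the projection over $\Z[1/N,\chi]$. Define~$\LL_{\chi}$ to be the $\chi$-eigensheaf of the diamond operators on $\pi_* \omega^7(-C)$. It is a reflexive sheaf of rank one on a regular surface, and hence is invertible. It is compatible with flat base change, and $\LL_{\chi}^{\sigma} = \LL_{\chi^{\sigma}}$.

The form~$\Delta^{1/2}$ has weight~$6$ and multiplier~$\nu$. Dividing by it identifies~$\LL_{\chi}$ over~$\C$ with the sheaf of holomorphic weight one forms with multiplier~$\nu\chi$ which vanish at the cusps. For a holomorphic form, vanishing at a cusp is equivalent to square integrability near it. Thus $\ker D = H^0(X,\LL_{\chi})$. In particular, conjugates of acyclic characters are acyclic.

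\begin{lemma} \label{lemma:bundles}
On~$X$, multiplication gives an isomorphism $\LL_{\chi} \otimes \LL_{\chibar} \simeq \Omega^1_X$, and~$\LL_{\chi}$ has degree~$g-1$. If~$\chi$ and~$\chi'$ are linked and $\psi = \chi/\chi'$ has order~$m$, then $P = \LL_{\chi} \otimes \LL_{\chi'}^{-1}$ is an $m$-torsion point of the Jacobian. It reduces to zero at any prime $\p \nmid N$ with $\psi \equiv 1 \bmod \p$.
\end{lemma}

\begin{proof}
At a cusp, local generators of~$\LL_{\chi}$ and~$\LL_{\chibar}$ vanish to orders~$\kappa$ and~$1-\kappa$ with $0 < \kappa < 1$. At an elliptic point of order~$e$, their orders of vanishing on the upper half plane lie in $[0,e-1]$ and have sum $-1 \bmod e$, so the sum is~$e-1$. In both cases the product generates~$\Omega^1_X$. The map $u \mapsto \overline{u \circ \iota}$ shows that the two bundles have equal degrees.

The cyclic cover of~$X_0(N)$ cut out by~$\psi$ is \'etale in characteristic zero, since the characters are linked. It is also \'etale at the generic point of each fibre over~$\Z[1/N]$, and hence everywhere by purity. The $\psi$-eigensheaf of its structure sheaf is then an $m$-torsion line bundle compatible with arbitrary base change. Its generic fibre is~$P$, and it is trivial modulo~$\p$ if~$\psi$ is.
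\end{proof}

\subsection{Deformation rings}
The substitution $z \mapsto 2z$ identifies forms of level $\Gamma(2) \cap \Gamma_1(N)$ with forms of level $\Gamma_0(4) \cap \Gamma_1(N)$. So the latter carry an action of~$S_3$, which commutes with the Hecke operators of odd index.

\begin{lemma} \label{lemma:two}
Let~$f$ be a cuspidal eigenform of this level in characteristic zero. If~$f$ is $\nu$-isotypic, then its Galois representation is irreducible at~$2$, and inertia at~$2$ acts through the two tame characters of order~$3$. If~$f$ lies in one of the other two isotypic components, then inertia at~$2$ acts unipotently.
\end{lemma}

\begin{proof}
The character~$\nu$ is the unique cuspidal representation of~$\GL_2(\F_2)$. A local component containing it is supercuspidal of depth zero and conductor~$4$. The other two irreducible representations have a vector fixed by a Borel subgroup, so a local component containing one of them has an Iwahori fixed vector. Now apply local--global compatibility~\cite{Car,DS}.
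\end{proof}

\begin{prop} \label{prop:galois}
Let~$\chi$ be primitive and acyclic, and let~$\p$ be an unramified prime of a cyclotomic field containing its values, lying over $p \nmid 6N$. Then $e(\chi,\p) = r(\chi,\p)$.
\end{prop}

\begin{proof}
Let~$\OL$ be the ring of integers of a large unramified extension~$E$ of the completion at~$\p$. Since~$\chi$ is acyclic and~$\LL_{\chi}$ has degree~$g-1$, we have
$$H^1(X_0(N)_{\OL},\LL_{\chi}) \simeq H^0(X_0(N)_{\OL},\LL_{\chi} \otimes E/\OL).$$
The Sylow $p$-subgroup of~$(\Z/N\Z)^{\times}$ acts freely on~$X_1(N)_{\OL}$, because the orders of stabilizers involve only primes dividing~$6N$. Forming the $\chi$-eigensheaf therefore commutes with tensoring by~$E/\OL$. So the module above is the $\nu$-isotypic summand~$M^{\nu}$ of the module~$M$ of Katz cusp forms of weight one, level~$4N$ and character~$\chi$ with coefficients in~$E/\OL$.

Decompose $M = \bigoplus M_{\rhobar}$ under the Hecke operators prime to~$2Np$, with~$\rhobar$ semisimple. Multiplication by the Hasse invariant takes a mod~$p$ eigenform to weight~$p$. There its eigenvalues lift to characteristic zero within the same isotypic component, as $p \nmid 6$. By Lemma~\ref{lemma:two}, $M^{\nu}$ is the sum of those~$M_{\rhobar}$ for which inertia at~$2$ has image of order~$3$. Such a~$\rhobar$ is irreducible, has determinant $\chi \bmod \p$, and is unramified at~$p$~\cite[Theorem~3.11]{CG}. Its conductor is~$4N$, since $\chi \bmod \p$ is still primitive.

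Conversely, let~$\rhobar$ occur in the definition of~$r(\chi,\p)$. Its determinant is unramified at~$2$ and its conductor exponent there is~$2$. So it is tame at~$2$ and has no inertial invariants. The eigenvalues $x^{\pm 1} \ne 1$ of a generator of tame inertia are permuted by squaring, and hence have order~$3$.

We now use~\cite[Theorem~1.4]{CG} in the following form. Let $p \ge 3$, and let~$\rhobar$ be odd, absolutely irreducible, unramified at~$p$, and of minimal conductor among its twists. Suppose that it is locally reducible at every ramified prime congruent to $-1 \bmod p$. Consider the weight one forms with coefficients in~$E/\OL$ whose level is the conductor of~$\rhobar$ and whose character is the Teichm\"uller lift of~$\det \rhobar$. Then the minimal deformation ring is isomorphic to the Hecke algebra of their $\rhobar$-part, and the Pontryagin dual of that part is a non-zero free module over it.

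The hypotheses hold for our~$\rhobar$, which is locally irreducible only at~$2$. On~$M_{\rhobar}$ we have $U_2 = 0$, and for $\ell \mid N$ the operator~$U_{\ell}$ acts as Frobenius on the unramified quotient of the universal deformation. The $q$-expansion principle, in the form of~\cite[Lemma~3.1]{Cal}, then shows that the free module has rank one. Adding the lengths proves the proposition.
\end{proof}

\section{Maass forms}

In this section we fix an odd character~$\chi'$, and~$D$ acts on $\HH = \HH(\chi')$. We may assume $g \ge 1$, since otherwise no other character is linked to~$\chi'$.

\subsection{Twisted operators}
Let~$\Lambda$ be the lattice of $\iota$-invariant classes in~$H^1(X,\Z)$. It has rank~$g$. Represent a basis of~$\Lambda$ by closed, real, $\iota$-invariant one-forms which vanish near the cusps and elliptic points. Let~$V$ and~$V_{\C}$ be their real and complex spans, and regard~$\Lambda$ as a lattice in~$V$. Since~$\iota^*$ exchanges~$H^{1,0}$ and~$H^{0,1}$, the projection $V_{\C} \rightarrow H^{0,1}(X)$ is an isomorphism.

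Let $a = A' dz + A \, d\zbar$ be a compactly supported $\iota$-invariant one-form, so that $A' = -A \circ \iota$. Put
$$B_a u = 4 \pi i y \cdot (Au) \circ \iota, \qquad D_a = D + B_a.$$
The operator~$B_a$ is bounded and commutes with multiplication by $\iota$-invariant functions. We have
\begin{equation} \label{eq:pairing}
( B_a u, u' ) = 4 \pi i \int A \, u \, \overline{u' \circ \iota} \ dx\,dy,
\end{equation}
from which $B_a^* = B_{\overline{a}}$. For an $\iota$-invariant function~$\phi$,
\begin{equation} \label{eq:gauge}
e^{2\pi i \phi} D_a e^{-2\pi i \phi} = D_{a - d\phi}.
\end{equation}
If $a \in V$, we may apply~\eqref{eq:gauge} on the upper half plane with $\phi(z) = \int_i^z a$. It shows that~$D_a$ is unitarily equivalent to~$D$ acting on forms with multiplier $\nu\chi'\psi_a$, where $\psi_a(\gamma) = \exp(2\pi i \int_{\gamma} a)$. In particular, the spectrum of~$D_a$ depends only on $a \bmod \Lambda$.

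Suppose that $\chi = \chi'\psi$ is linked to~$\chi'$, with~$\psi$ of order~$m$. Then~$\psi$ is a character of~$H_1(X,\Z)$, so $\psi = \exp(2\pi i \lambda_0/m)$ for some $\lambda_0 \in H^1(X,\Z)$ with $\iota^*\lambda_0 \equiv \lambda_0 \bmod m$. Since~$m$ is odd, we can replace~$\lambda_0$ by $\frac{m+1}{2}(\lambda_0 + \iota^*\lambda_0)$. Thus
\begin{equation} \label{eq:b}
\psi = \psi_b \quad \text{for some } b \in \tfrac{1}{m}\Lambda.
\end{equation}

For $a \in V_{\C}$, let~$\OL(a)$ be the trivial smooth line bundle with holomorphic structure $\overline{\partial} + 2\pi i a^{0,1}$. The map
$$\Phi: V_{\C} \rightarrow \Pic^{g-1}(X), \qquad a \mapsto \LL_{\chi'} \otimes \OL(a),$$
is a universal covering, and its period lattice~$\Pi$ contains~$\Lambda$. We have $\Phi(b) = \LL_{\chi}$ and
\begin{equation} \label{eq:kernel}
\ker D_a = H^0(X,\Phi(a)).
\end{equation}

\begin{lemma} \label{lemma:local}
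There exists $\delta > 0$ with the following property. If $h(t) = \int \widehat{h}(s) e^{ist} ds$ with $\widehat{h} \in C_c^{\infty}(-\delta,\delta)$, then $\Tr(B_c h(D_a)) = \Tr(B_c h(D))$ for all $a,c \in V$.
\end{lemma}

\begin{proof}
Cover the supports of the forms in~$V$ by finitely many open sets~$U_j$ which avoid the cusps and elliptic points. Choose each~$U_j$ to be either an $\iota$-stable disc or a pair of disjoint discs exchanged by~$\iota$. Take $\iota$-invariant functions $\beta_j \in C_c^{\infty}(U_j)$ with sum~$1$ on these supports. Let~$2\delta$ be smaller than the distance from the support of each~$\beta_j$ to the complement of~$U_j$.

On~$U_j$ the form~$a$ has an $\iota$-invariant primitive. Cutting it off, we obtain a real invariant function~$\phi$ such that $a - d\phi$ vanishes within distance~$\delta$ of the support of~$\beta_j$. By Lemma~\ref{lemma:dirac}(1), for $|s| < \delta$ the function $e^{isD}\beta_j u$ also solves the evolution equation of~$D_{a-d\phi}$. Hence $h(D_{a-d\phi})\beta_j = h(D)\beta_j$. By~\eqref{eq:gauge},
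$$\Tr(B_c h(D_a)\beta_j) = \Tr(B_c h(D_{a-d\phi})\beta_j) = \Tr(B_c h(D)\beta_j).$$
Sum over~$j$, using $\sum \beta_j B_c = B_c$.
\end{proof}

We call a function~$h$ as in Lemma~\ref{lemma:local} \emph{band limited}.

\subsection{Regularized sums}
For $a \in V$, let~$\mu_a$ be the counting measure of the spectrum of~$D_a$ minus that of~$D$. Call a smooth function~$f$ on~$\R$ \emph{moderate} if $f^{(j)}(t) = O((1+|t|)^{1-j})$ for every $j \ge 0$. Since the spectra are discrete, the next proposition also applies to~$\mathrm{sign}$ and~$\mathbf{1}_{t<0}$, and to~$\log$ when~$0$ is not an eigenvalue.

\begin{prop} \label{prop:limits}
Let $a \in V$. There is a continuous function $M_a(t) = O(1+t^2)$ such that, for every moderate~$f$ and every Schwartz function~$w$ with $w(0) = 1$,
\begin{equation} \label{eq:limit}
\langle f \rangle_a := \lim_{T \rightarrow \infty} \int f(t) w(t/T) \, d\mu_a(t) = -\int f^{(5)}(t) M_a(t) \, dt.
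\end{equation}
In particular, $\langle 1 \rangle_a = 0$. If $ma \in \Lambda$, then $m \langle \mathbf{1}_{t<0} \rangle_a \in \Z$.
\end{prop}

\begin{proof}
By~\cite[VII, Theorem~3.9]{Kato}, the eigenvalues~$t_j(s)$ of~$D_{sa}$ and an orthonormal basis of eigenvectors~$u_j(s)$ can be chosen to be analytic in $s \in \R$. Then $t_j' = (B_a u_j,u_j)$, so $|t_j'| \le \|B_a\|$. Let~$H$ be a function whose derivative~$h$ is band limited. Integrating $\sum t_j' h(t_j) = \Tr(B_a h(D_{sa}))$ and using Lemma~\ref{lemma:local}, we obtain
\begin{equation} \label{eq:flow}
\sum_j \bigl( H(t_j(1)) - H(t_j(0)) \bigr) = \Tr(B_a h(D)).
\end{equation}
The right hand side is linear in~$a$.

Suppose first that~$H$ is itself band limited. The left hand side is then $\int H \, d\mu_a$, which vanishes for $a \in \Lambda$. By linearity it vanishes for all $a \in V$. So the Fourier transform of~$\mu_a$ is zero on $(-\delta,\delta)$.

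Choose $\beta \in C_c^{\infty}(-\delta,\delta)$ equal to~$1$ near~$0$. The Fourier multiplier $(1-\beta(s))/(is)^5$ is convolution with a continuous, rapidly decreasing function~$k$. Put $M_a = \mu_a * k$. Then $M_a^{(5)} = \mu_a$, and $M_a = O(1+t^2)$ by Lemma~\ref{lemma:dirac}(2). The fifth derivative of $f(t)w(t/T)$ is $O((1+|t|)^{-4})$, uniformly for $T \ge 1$. Integration by parts and dominated convergence give~\eqref{eq:limit}.

Now take~$H$ with band limited derivative and with $H(-\infty) = 0$, $H(\infty) = 1$. If~$\widehat{w}$ has compact support, then $H(t)w(t/T)$ is band limited for large~$T$. Hence $\langle H \rangle_a = 0$. The function $H - \mathbf{1}_{t \ge 0}$ decreases rapidly, so~\eqref{eq:flow} gives
$$\langle \mathbf{1}_{t<0} \rangle_a = \int (H - \mathbf{1}_{t \ge 0}) \, d\mu_a = \Tr(B_a h(D)) - \sum_j \bigl( \mathbf{1}_{t_j(1) \ge 0} - \mathbf{1}_{t_j(0) \ge 0} \bigr).$$
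The last sum has finitely many non-zero terms. Thus $\langle \mathbf{1}_{t<0} \rangle_a$ is congruent modulo~$\Z$ to a linear function of~$a$. Since it vanishes on~$\Lambda$, the final assertion follows.
\end{proof}

\subsection{The product as a theta function}
From now on~$\chi'$ is acyclic. Let $\Theta \subset \Pic^{g-1}(X)$ be the theta divisor, which consists of the bundles having a non-zero section. For $a \in V$ with $\Phi(a) \notin \Theta$, put $\tau(a) = \exp \langle \log \rangle_a$. With~$b$ as in~\eqref{eq:b}, we have $\tau(b) = \tau(\chi,\chi')$.

We shall compare~$\tau$ with the regularized Fredholm determinant
$$F(a) = {\det}_3(1 + B_a D^{-1}).$$
By~\cite[Chapter~9]{Sim}, $F$ is entire on~$V_{\C}$, satisfies $\log |F(a)| \le O(\|a\|^3)$, and vanishes exactly where~$D_a$ is not invertible.

\begin{lemma} \label{lemma:divisor}
The divisor of~$F$ is~$\Phi^*\Theta$.
\end{lemma}

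\begin{proof}
The supports agree by~\eqref{eq:kernel}. The divisor~$\Theta$ is reduced, and the bundles with a one-dimensional space of sections are dense in it. So it suffices to show that $dF \ne 0$ at any~$a$ with $\ker D_a = \C u$ and $u \ne 0$.

The operator~$D_a$ has index zero, so the kernel of its adjoint~$D_{\overline{a}}$ is also a line~$\C u'$. Near~$a$, the function~$F$ is a unit times the $1 \times 1$ Schur complement determined by~$u$ and~$u'$. The derivative of that complement in the direction~$c$ is a non-zero multiple of $(B_c u,u')$. The equations $D_a u = 0$ and $D_{\overline{a}} u' = 0$ say that
$$\partial_{\zbar} u = -2\pi i A u, \qquad \partial_{\zbar} \, \overline{u' \circ \iota} = 2\pi i A \, \overline{u' \circ \iota}.$$
Hence $u \cdot \overline{u' \circ \iota} \, dz$ is a non-zero holomorphic differential. It is regular at the cusps and elliptic points by Lemma~\ref{lemma:bundles}. By~\eqref{eq:pairing} and Serre duality, $(B_c u,u') \ne 0$ for some $c \in V_{\C} \simeq H^{0,1}(X)$.
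\end{proof}

\begin{prop} \label{prop:theta}
The function~$\tau$ extends to a $\Lambda$-periodic entire function on~$V_{\C}$, of order at most~$3$, with divisor~$\Phi^*\Theta$.
\end{prop}

\begin{proof}
We show that $\tau = F e^{Q}$ for a polynomial~$Q$ of degree at most two. Let $(k_0,k_1,k_2,k_3) = (1,-3,3,-1)$, and put
$$R_T(t) = \prod_{j=0}^{3} (t + ijT)^{k_j}, \qquad G_T(a) = \det R_T(D_a).$$
Since $R_T(t) = 1 + O(t^{-3})$, the function~$G_T$ is an ordinary Fredholm determinant. It is holomorphic on any given ball in~$V_{\C}$ once~$T$ is large. For real~$a$, formula~\eqref{eq:limit} shows that $\langle \log(t+iy) \rangle_a \rightarrow 0$ as $y \rightarrow \infty$. Therefore, when $\Phi(a) \notin \Theta$,
\begin{equation} \label{eq:converge}
\int \sum_{j=0}^{3} k_j \log(t+ijT) \, d\mu_a(t) \longrightarrow \langle \log \rangle_a, \qquad \frac{G_T(a)}{G_T(0)} \longrightarrow \tau(a).
\end{equation}

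For real~$a$ and~$c$, differentiating the eigenvalues gives
$$\partial_c \log G_T(a) = \Tr\bigl(B_c \cdot (R_T'/R_T)(D_a)\bigr).$$
The operator $(R_T'/R_T)(D_a) = \sum k_j (D_a + ijT)^{-1}$ is a constant times a product of four resolvents, so it is meromorphic in~$a$ for the trace norm. The identity therefore holds for complex~$a$ and~$c$, and we may differentiate it twice more:
$$\partial_c^3 \log G_T(a) = 2 \sum_{j=0}^{3} k_j \Tr\bigl( (B_c (D_a + ijT)^{-1})^3 \bigr).$$
The term $j = 0$ equals $\partial_c^3 \log F(a)$. Indeed, for an operator~$S$ of finite rank, $\log \det_3(1+S)$ and $\log \det(1+S)$ differ by a quadratic polynomial in~$S$. The resulting formula for third derivatives extends to~$\mathcal{S}_3$ by continuity.

The terms with $j \ge 1$ are holomorphic on our ball, so~$G_T/F$ has neither zeros nor poles there. They also tend to zero uniformly as $T \rightarrow \infty$, because the $\mathcal{S}_3$-norms of the resolvents do. Let~$E_T$ be the logarithm of $G_T(a)/(G_T(0)F(a))$ which vanishes at~$0$. Then $E_T = Q_T + o(1)$ on every ball, where~$Q_T$ is the quadratic Taylor polynomial of~$E_T$ at~$0$.

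By the first limit in~\eqref{eq:converge}, $E_T$ converges pointwise on a neighbourhood of~$0$ in~$V$. So~$Q_T$ converges to a polynomial~$Q$, and the second limit gives $\tau = Fe^Q$. This is the required extension. It is $\Lambda$-periodic on~$V$, and hence on~$V_{\C}$.
\end{proof}

\begin{corr} \label{corr:rational}
If $mb \in \Lambda$, then $(\tau(a+b)/\tau(a))^m = f(\Phi(a))$ for a rational function~$f$ on $\Pic^{g-1}(X)$.
\end{corr}

\begin{proof}
Let $\gamma \in \Pi$. The quotient $\tau(a+\gamma)/\tau(a)$ has no zeros or poles, so it equals $\exp Q_{\gamma}(a)$ with~$Q_{\gamma}$ entire. Hadamard's theorem, applied on lines through the origin, shows that~$Q_{\gamma}$ is a polynomial of degree at most~$3$. For $\lambda \in \Lambda$, the difference $Q_{\gamma}(a+\lambda) - Q_{\gamma}(a)$ is a constant in~$2\pi i \Z$. The first derivatives of~$Q_{\gamma}$ are therefore $\Lambda$-periodic polynomials, and so they are constant. It follows that $m(Q_{\gamma}(a+b) - Q_{\gamma}(a)) \in 2\pi i \Z$. Hence the given meromorphic function is invariant under~$\Pi$.
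\end{proof}

\section{Passage from the real places to characteristic~$p$}

\subsection{A canonical rational function} \label{section:function}
Let $\chi,\chi',m$ and~$K$ be as in Theorem~\ref{theorem:main}, and put $P = \LL_{\chi} \otimes \LL_{\chi'}^{-1}$. Let~$J$ be the scheme~$\Pic^{g-1}$ of~$X_0(N)$ over~$\Z[1/N]$. It is smooth and projective with geometrically integral fibres, and~$\Theta$ is a relative effective Cartier divisor on it. Let~$\Theta_P$ be the pullback of~$\Theta$ under $L \mapsto L \otimes P$.

Since~$P$ is killed by~$m$, the theorem of the square provides a rational function~$f_0$ on~$J_K$ with divisor $m(\Theta_P - \Theta)$. The product
$$c_0 = \prod_{j=0}^{m-1} f_0(L \otimes P^j)$$
has trivial divisor, so it is a constant in~$K^{\times}$. Define $W_P = f_0^m/c_0$. This function does not change when~$f_0$ is multiplied by a scalar. It therefore depends only on~$P$ and~$m$, it is compatible with extension of scalars, and $W_P^{\sigma} = W_{P^{\sigma}}$.

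\begin{prop} \label{prop:value}
We have $\tau(\chi,\chi')^{m^2} = W_P(\LL_{\chi'})$.
\end{prop}

\begin{proof}
Take~$b$ as in~\eqref{eq:b}. By Proposition~\ref{prop:theta}, the function~$f$ of Corollary~\ref{corr:rational} has divisor $m(\Theta_P - \Theta)$. So over~$\C$ we may use it as~$f_0$. The corresponding product telescopes to $(\tau(a+mb)/\tau(a))^m = 1$. Thus $W_P = f^m$. Now evaluate at $a = 0$, where $\tau(0) = 1$.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:main}}
The limits exist and~$m \cdot n$ is an integer by Proposition~\ref{prop:limits} and~\eqref{eq:b}. Since $\tau = |\tau|e^{\pi i n}$ and~$m$ is odd, $\alpha = \tau^{m^2}$ is real with sign~$(-1)^{mn}$. This is~(2).

By Proposition~\ref{prop:value}, $\alpha$ lies in~$K$. The conjugate pair $(\chi^{\sigma},\chi'^{\sigma})$ is again linked and acyclic, so the same proposition gives
$$\alpha(\chi,\chi')^{\sigma} = W_{P^{\sigma}}(\LL_{\chi'^{\sigma}}) = \alpha(\chi^{\sigma},\chi'^{\sigma}).$$
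All these numbers are real, which proves~(1).

Let $\p \nmid N$, and put $\OL = \OL_{K,\p}$. The special fibre of~$J_{\OL}$ is integral. We may therefore scale~$f_0$ so that its divisor on~$J_{\OL}$ is exactly $m(\Theta_P - \Theta)$, and then $c_0 \in \OL^{\times}$. The cohomology of a line bundle of degree~$g-1$ over~$\OL$ is computed by a square matrix, whose determinant defines the pullback of~$\Theta$. If that determinant is non-zero, its valuation is the length of~$H^1$. Thus the section~$\LL_{\chi'}$ of~$J_{\OL}$ meets~$\Theta$ with multiplicity~$e(\chi',\p)$ and meets~$\Theta_P$ with multiplicity~$e(\chi,\p)$. We obtain
$$\ord_{\p} \, \alpha = m \cdot \ord_{\p} \, f_0(\LL_{\chi'}) = m^2 \bigl( e(\chi,\p) - e(\chi',\p) \bigr).$$
Together with Proposition~\ref{prop:galois}, this proves~(3).

Finally, suppose that $\chi \equiv \chi' \bmod \p$. By Lemma~\ref{lemma:bundles}, $\Theta_P$ and~$\Theta$ agree on the special fibre. So~$f_0$ restricts there to a non-zero constant, whose $m$th power is $c_0 \bmod \p$. If $e(\chi',\p) = 0$, then~$f_0$ is regular along the section~$\LL_{\chi'}$, and so $\alpha \equiv 1 \bmod \p$. \qed

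\subsection{Proof of Theorem~\ref{theorem:congruence}}
The hypothesis implies that~$\eps$ is acyclic and that $\ell \nmid h(\eps)$. We saw in~\S\ref{section:deduction} that~$\chi$ is acyclic. Let~$A$ be the norm of~$\alpha(\chi,\eps)$ from~$\Q(\zeta_{\ell})^+$ to~$\Q$. By Theorem~\ref{theorem:main}(3), the prime-to-$q$ part of~$A^2$ is
$$\bigl( h(\chi)/h(\eps)^{\ell-1} \bigr)^{\ell^2}.$$
Hence~$h(\chi)$ is a square. By parts~(1) and~(2) of the same theorem, and by~\eqref{eq:eta} with $h_0 = 0$, there is an integer~$k$ such that
$$A = q^k \left( \frac{\sqrt{h(\chi)}}{h(\eps)^{(\ell-1)/2}} \right)^{\ell^2} \prod_{\sigma} (-1)^{\xi(\chi^{\sigma})}.$$
Part~(4) gives $A \equiv 1 \bmod \ell$. Since $q \equiv 1 \bmod \ell$, the theorem follows from Fermat's little theorem and Euler's criterion. \qed

\begin{remark}
The numbers~$\alpha$ are not always totally positive. Take $N = 11$, let~$\eps$ be the quadratic character, and let~$\psi$ have order~$5$. Here $g = 1$, and~$\LL_{\eps}$ has the section $(\Delta(z)\Delta(11z))^{1/24}$, so $h_0 = 1$. The norm of $\alpha(\eps\psi^2,\eps\psi) \in \Q(\sqrt{5})$ is $\alpha(\eps\psi^{-1},\eps\psi)$. By Lemma~\ref{lemma:dirac}(3), this equals $\exp(25 \pi i \, \eta(\eps\psi))$, which is~$-1$ by~\eqref{eq:eta}. Theorem~\ref{theorem:main}(1) would therefore be false with~$|t|$ in place of~$t$.
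\end{remark}

\begin{thebibliography}{AMV}

\bibitem[AMV]{AMV} L.~Alvarez-Gaum\'e, G.~Moore and C.~Vafa, \emph{Theta functions, modular invariance, and strings}, Comm. Math. Phys. \textbf{106} (1986), 1--40.

\bibitem[APS]{APS} M.~Atiyah, V.~Patodi and I.~Singer, \emph{Spectral asymmetry and Riemannian geometry III}, Math. Proc. Cambridge Philos. Soc. \textbf{79} (1976), 71--99.

\bibitem[BV]{BV} N.~Bergeron and A.~Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu \textbf{12} (2013), 391--447.

\bibitem[Buz]{Buz} K.~Buzzard, \emph{Computing weight one modular forms over $\C$ and $\overline{\F}_p$}, arXiv:1205.5077.

\bibitem[Cal]{Cal} F.~Calegari, \emph{Non-minimal modularity lifting in weight one}, arXiv:1502.00029.

\bibitem[CG]{CG} F.~Calegari and D.~Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. \textbf{211} (2018), 297--433.

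\bibitem[Car]{Car} H.~Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986), 409--468.

\bibitem[Che]{Che} P.~Chernoff, \emph{Essential self-adjointness of powers of generators of hyperbolic equations}, J. Funct. Anal. \textbf{12} (1973), 401--414.

\bibitem[CPT]{CPT} T.~Chinburg, G.~Pappas and M.~Taylor, \emph{Cubic structures, equivariant Euler characteristics and lattices of modular forms}, Ann. of Math. \textbf{170} (2009), 561--608.

\bibitem[DS]{DS} P.~Deligne and J.-P.~Serre, \emph{Formes modulaires de poids~$1$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{7} (1974), 507--530.

\bibitem[DFI]{DFI} W.~Duke, J.~Friedlander and H.~Iwaniec, \emph{The subconvexity problem for Artin $L$-functions}, Invent. Math. \textbf{149} (2002), 489--577.

\bibitem[Edi]{Edi} B.~Edixhoven, \emph{Comparison of integral structures on spaces of modular forms of weight two, and computation of spaces of forms mod~$2$ of weight one}, with appendices by J.-F.~Mestre and G.~Wiese, J. Inst. Math. Jussieu \textbf{5} (2006), 1--34.

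\bibitem[Fay]{Fay} J.~Fay, \emph{Kernel functions, analytic torsion, and moduli spaces}, Mem. Amer. Math. Soc. \textbf{96} (1992), no.~464.

\bibitem[FP]{FP} G.~Freixas i Montplet and A.-M.~von Pippich, \emph{Riemann--Roch isometries in the non-compact orbifold setting}, arXiv:1604.00284.

\bibitem[Hej]{Hej} D.~Hejhal, \emph{The Selberg trace formula for $\mathrm{PSL}(2,\R)$, Vol.~2}, Lecture Notes in Math. \textbf{1001}, Springer, 1983.

\bibitem[IKM]{IKM} S.~Iyengar, C.~Khare and J.~Manning, \emph{Congruence modules and the Wiles--Lenstra--Diamond numerical criterion in higher codimensions}, Invent. Math. \textbf{238} (2024).

\bibitem[Kat]{Kato} T.~Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.

\bibitem[Mum]{Mum} D.~Mumford, \emph{Abelian varieties}, Oxford University Press, 1970.

\bibitem[OT]{OT} C.~Okonek and A.~Teleman, \emph{Abelian Yang--Mills theory on Real tori and theta divisors of Klein surfaces}, arXiv:1011.1240.

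\bibitem[Qui]{Qui} D.~Quillen, \emph{Determinants of Cauchy--Riemann operators over a Riemann surface}, Funct. Anal. Appl. \textbf{19} (1985), 31--34.

\bibitem[RS]{RS} D.~Ray and I.~Singer, \emph{Analytic torsion for complex manifolds}, Ann. of Math. \textbf{98} (1973), 154--177.

\bibitem[Sch]{Sch} G.~Schaeffer, \emph{Hecke stability and weight~$1$ modular forms}, arXiv:1406.0408.

\bibitem[Sim]{Sim} B.~Simon, \emph{Trace ideals and their applications}, 2nd ed., American Mathematical Society, 2005.

\bibitem[Wit]{Wit} E.~Witten, \emph{Fermion path integrals and topological phases}, Rev. Mod. Phys. \textbf{88} (2016), 035001.

\end{thebibliography}

\end{document}
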